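\documentclass[oneside,english]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem*{maintheorem}{Theorem~\ref{thm:main}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Pin}{\mathrm{Pin}(2)}
\newcommand{\SWF}{\mathit{SWF}}
\DeclareMathOperator{\Arf}{Arf}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}

\title{Slice obstructions for cables from the Arf invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

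\begin{document}

\begin{abstract}
We show that if a knot in $S^3$ has Arf invariant one, then all of its cables, and all of its iterated cables, have infinite order in the smooth concordance group. This replaces the twisting hypothesis in theorems of Aceto--Castro--Miller--Park--Stipsicz and Kang--Park--Taniguchi by its consequence for the Arf invariant. Even cables are treated by comparing real Seiberg--Witten theory on a branched cover of a knot trace with the $\Pin$-equivariant theory of $+1$-surgery on the companion. Odd cables are treated with involutive knot Floer homology. The statement fails for knots in homology spheres.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

We work in the smooth category, and all Floer groups have coefficients in $\F=\Z/2\Z$. Let $K\subset S^3$ be a knot with meridian $\mu$ and Seifert longitude $\lambda$. For coprime integers $p\ge 2$ and $q$, the \emph{cable} $K_{p,q}$ is the curve of class $p\lambda+q\mu$ on the boundary of a tubular neighborhood of $K$. An \emph{iterated cable} of $K$ is the result of one or more such operations. We write $O$ for the unknot, $E$ for the figure eight knot, $-K$ for the reversed mirror image of $K$, and $\mathcal C$ for the concordance group.

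If $K$ is slice, then so is $K_{p,\pm1}$. Miyazaki \cite[Question~3]{Miy94} asked about the converse, and Kang and Park proposed a stronger statement.

\begin{conjecture}[{\cite[Conjecture~1]{KP22}}]\label{conj}
The cable $K_{p,q}$ has finite order in $\mathcal C$ if and only if $K$ is slice and $|q|=1$.
\end{conjecture}

Signatures and the $\varepsilon$-invariant settle this for many knots, but they say nothing about $K_{p,1}$ when $K$ itself has finite order. There the known results concern special families. The knot $E_{p,1}$ was shown to have infinite order for odd $p$ by Hom--Kang--Park--Stoffregen \cite{HKPS22}, and for $p=2$ by Dai--Kang--Mallick--Park--Stoffregen \cite{DKMPS24}. Both results extend to Floer thin knots of finite order with Arf invariant one \cite{KP22,DKMPS24}. Aceto--Castro--Miller--Park--Stipsicz \cite[Theorem~2.3]{ACMPS23} proved that $K_{2,1}$ is not slice if $K$ becomes slice after full negative twists along two disjoint disks, with linking numbers one and three. Building on their construction, Kang--Park--Taniguchi \cite{KPT26,KPT25} proved that every cable of $E$ has infinite order, and that the same holds for Floer thin knots satisfying this twisting hypothesis. (See \cite{Hak26} for another approach to the even cables of $E$.)

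The twisting hypothesis forces $\Arf(K)=1$ \cite[Remark~2.4]{ACMPS23}. Our main result is that nothing more is needed.

\begin{maintheorem}
Let $K\subset S^3$ be a knot with $\Arf(K)=1$. Then every iterated cable of $K$ has infinite order in $\mathcal C$. In particular, Conjecture~\ref{conj} holds for $K$.
\end{maintheorem}

Thus the conjecture holds outside a subgroup of index two in $\mathcal C$. We do not settle it for knots with Arf invariant zero.

When $p$ is even, $K_{p,1}$ has Arf invariant zero and may be algebraically slice, so the Arf invariant of $K$ has to be recovered indirectly. Suppose for example that $K_{2,1}$ is slice. Then twice the generator of the second homology of the $+1$-trace of $K$ is represented by an embedded sphere, just like the conic in $\mathbb{CP}^2$. The double cover branched along this sphere is spin, and its boundary consists of two copies of $S^3_1(K)$ exchanged by the deck transformation. Real Seiberg--Witten theory on the cover therefore constrains the ordinary Floer homotopy type of $S^3_1(K)$, with the symmetry group $\Pin$ reduced to $\Z/4$. This constraint turns out to be incompatible with $S^3_1(K)$ having Rokhlin invariant one. Section~\ref{sec:even} carries this out for all even cables, their multiples, and their satellites.

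When $p$ is odd, $K_{p,1}$ has Arf invariant one, and the difficulty is to exclude even order. In Section~\ref{sec:odd} we show that a cable of finite order has locally trivial involutive knot Floer complex, and that this forces its Arf invariant to vanish. Section~\ref{sec:homology} shows that the main theorem fails if $S^3$ is replaced by the boundary of a contractible $4$-manifold.

\section{Obstructing sliceness of even cables}\label{sec:even}

This section is devoted to the following theorem.

\begin{theorem}\label{thm:even}
Let $K$ be a knot with $\Arf(K)=1$, let $p\geq 2$ be even, and let $P$ be a pattern of nonzero winding number such that $P(O)$ is slice. Then $P(K_{p,1})$ has infinite order in $\mathcal C$.
\end{theorem}

The pattern $P$ is allowed to be trivial. Several ideas in the proof come from earlier work. Applying the real Seiberg--Witten theory of Konno--Miyazawa--Taniguchi \cite{KMT25,KMT24} to a branched cover whose degree is the $2$-part of $p$ is the method of \cite{KPT25}. For double covers and odd winding number, Miyazawa--Park--Taniguchi \cite{MPT25} showed that the real local class is unaffected by a pattern such as $P$. Deleting the spheres of a Wu class goes back to \cite{FF00,Sav02}, and Fukumoto--Taniguchi \cite{FT26} have developed the real version of this orbifold technique. The comparison between $\Z/4$- and $\Pin$-equivariant cohomology follows Stoffregen \cite{Sto17}. What is new is that the trace of $K$ takes the place of the annulus in $2\mathbb{CP}^2$ from \cite{ACMPS23}, and that Proposition~\ref{prop:arf} then detects the Arf invariant.

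Recall that $V_0(K)=-\frac12 d(S^3_1(K))$ is a nonnegative concordance invariant, and that it is subadditive under connected sum \cite{BCG17}.

\begin{lemma}\label{lem:V0}
If $Q$ is a pattern of nonzero winding number and $Q(O)$ is slice, then $V_0(Q(K))=V_0(K)$ and $V_0(-Q(K))=V_0(-K)$.
\end{lemma}

\begin{proof}
By \cite[Theorem~2.1]{CFHH13}, there is a rational homology cobordism between $S^3_0(K)$ and $S^3_0(Q(K))$. Its intersection form vanishes, so it carries a spin$^c$ structure with torsion first Chern class. The correction term with totally twisted coefficients is invariant under such cobordisms, and for $S^3_0(K)$ it equals $d(S^3_{-1}(K))-\frac12=2V_0(-K)-\frac12$ \cite{BG18}. This gives the second equality. The first follows by taking mirror images.
\end{proof}

For a rational homology sphere $Y$ with a spin$^c$ structure, let $\SWF(Y)$ be Manolescu's $S^1$-equivariant stable homotopy type \cite{Man03}. We write $H^*_G(Y)$ for the reduced $G$-equivariant Borel cohomology of $\SWF(Y)$. We use the following standard facts.

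\begin{enumerate}
\item[(a)] $H^*_{S^1}(Y)$ is a module of rank one over $H^*(BS^1)=\F[u]$, and the least degree of a non-torsion class is $d(Y)$ \cite{LM18,KLT20,Ram18}. If $Y$ has positive scalar curvature, then $\SWF(Y)$ is the sphere $(\C^{d(Y)/2})^+$ \cite{Man03}.
\item[(b)] A spin$^c$ $4$-manifold with $b_1=0$, bounded by a union of rational homology spheres, has a relative Bauer--Furuta invariant \cite{Man03,Kha15}. These invariants compose when two manifolds are glued along a boundary component \cite{Man07,KLS23}. A negative definite cobordism $(W,\s)$ from $Y_0$ to $Y_1$ thus induces an $\F[u]$-linear map $F_{W,\s}\colon H^*_{S^1}(Y_1)\to H^*_{S^1}(Y_0)$. It lowers degree by $(c_1(\s)^2+b_2(W))/4$ and takes non-torsion classes to non-torsion classes.
\item[(c)] For spin structures the symmetry group is $\Pin=S^1\cup jS^1$ \cite{Man16}. If $Y$ is an integer homology sphere, then $\SWF(Y)$ is the formal desuspension of a finite complex $\mathcal I$ by $\widetilde{\mathbb R}^s\oplus\mathbb H^{\ell/2}$. Here $\mathcal I^{S^1}\simeq(\widetilde{\mathbb R}^s)^+$, the action is free away from $\mathcal I^{S^1}$, and the integer $\ell$ reduces modulo $2$ to the Rokhlin invariant of $Y$. For a cobordism between integer homology spheres, $j^*$ intertwines $F_{W,\s}$ and $F_{W,\bar\s}$.
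\end{enumerate}

Let $Y$ be an integer homology sphere, and let $G$ be one of $\{\pm1\}$, $\Z/4=\langle j\rangle$, $S^1$ and $\Pin$. Restriction to $\mathcal I^{S^1}$ followed by the Thom isomorphism gives a map
\[
\rho\colon H^k_G(Y)\longrightarrow H^{k+2\ell}(BG).
\]
For $G=S^1$, its kernel is the torsion submodule. By a \emph{local map} we mean a $\Z/4$-equivariant stable map $S^0\to\SWF(Y)^{\wedge M}$, for some $M\ge1$, which is a homotopy equivalence on the fixed sets of $-1$. If a local map exists, then for $G\subset\Z/4$ as above and homogeneous classes $c_1,\dots,c_M\in H^*_G(Y)$,
\begin{equation}\label{eq:local}
\rho(c_1)\cdots\rho(c_M)\ne0\quad\Longrightarrow\quad \deg c_1+\dots+\deg c_M\ge0 .
\end{equation}
Indeed, $c_1\times\dots\times c_M$ then pulls back to a nonzero class in $\widetilde H^*_G(S^0)=H^*(BG)$.

\begin{proposition}\label{prop:arf}
Let $Y=S^3_1(K)$, and suppose that there is a local map $S^0\to\SWF(Y)^{\wedge M}$. Then $V_0(K)=0$. If in addition $V_0(-K)=0$, then $\Arf(K)=0$.
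\end{proposition}

\begin{proof}
Take a non-torsion class of degree $d(Y)$ in $H^*_{S^1}(Y)$ and restrict it to $\{\pm1\}$. Since $u$ restricts to a nonzero element of the polynomial ring $H^*(B\{\pm1\})$, applying \eqref{eq:local} to $M$ copies of this class gives $d(Y)\ge0$. Hence $V_0(K)=0$.

Now assume $V_0(-K)=0$. We claim that there is a non-torsion class $a\in H^0_{S^1}(Y)$ with $j^*a=a$. The $2$-handle cobordisms $W_+$ from $Y$ to $S^3$ and $W_-$ from $S^3$ to $S^3_{-1}(K)$ both have intersection form $\langle-1\rangle$. The knot $K$ bounds a disk in each of them, and these disks form a sphere $S$ of square $-2$ in $W=W_+\cup W_-$. The class of $S$ is characteristic. Let $\s$ be the spin$^c$ structure with $c_1(\s)=\PD[S]$.

The structures $\s$ and $\bar\s=\s-\PD[S]$ agree outside a tubular neighborhood $\nu(S)$. By (a), the module $H^*_{S^1}(\partial\nu(S))$ is free of rank one. The two maps from it to $\F[u]$ induced by $(\nu(S),\s)$ and $(\nu(S),\bar\s)$ are nonzero and have the same degree, so they are equal. Since $\SWF(\partial\nu(S))$ is a sphere, the gluing law and the Thom isomorphism give $F_{W,\s}=F_{W,\bar\s}$.

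Since $d(S^3_{-1}(K))=2V_0(-K)=0$, there is a non-torsion class $y\in H^0_{S^1}(S^3_{-1}(K))$. Both $F_{W_-,\s}(y)$ and $F_{W_-,\bar\s}(y)$ are nonzero elements of $H^0_{S^1}(S^3)=\F$, so both equal $1$. The class $a=F_{W_+,\s}(1)$ therefore satisfies
\[
a=F_{W,\s}(y)=F_{W,\bar\s}(y)=F_{W_+,\bar\s}(1)=j^*a,
\]
which proves the claim.

Recall that $H^*(B\Pin)=\F[\eta,v]/(\eta^3)$ and $H^*(B\Z/4)=\F[\eta,u]/(\eta^2)$, where $\eta,u,v$ have degrees $1,2,4$. The double cover $BS^1\to B\Pin$ has mod $2$ Euler class $\eta$. The circle bundle $B\Z/4\to B\Pin$ has Euler class $\eta^2$, because $\eta^2$ pulls back to zero. We obtain Gysin sequences, compatible with $\rho$:
\begin{gather*}
H^{k-1}_{\Pin}(Y)\xrightarrow{\ \eta\ }H^k_{\Pin}(Y)\xrightarrow{\res}H^k_{S^1}(Y)\xrightarrow{\ \tr\ }H^k_{\Pin}(Y)\xrightarrow{\ \eta\ }H^{k+1}_{\Pin}(Y),\\
H^{k-2}_{\Pin}(Y)\xrightarrow{\ \eta^2\ }H^k_{\Pin}(Y)\xrightarrow{\res}H^k_{\Z/4}(Y)\xrightarrow{\ \pi_!\ }H^{k-1}_{\Pin}(Y)\xrightarrow{\ \eta^2\ }H^{k+1}_{\Pin}(Y).
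\end{gather*}

Suppose that $\Arf(K)=1$. Then $Y$ has Rokhlin invariant one, so $\ell=2e+1$ is odd and $\rho(a)=u^{2e+1}$. Exactness of the first sequence for a point shows that $\rho(\tr a)=\eta^2v^e$. Since $\res(\tr a)=a+j^*a=0$, we have $\tr a=\eta b$ for some $b\in H^{-1}_{\Pin}(Y)$, and necessarily $\rho(b)=\eta v^e$. Next, $\eta^2b=\eta\tr a=0$, so $b=\pi_!(a')$ for some $a'\in H^0_{\Z/4}(Y)$. As $\rho(b)\neq0$, we have $\rho(a')\ne0$, that is, $\rho(a')=u^{2e+1}$. Finally, the restriction $b'\in H^{-1}_{\Z/4}(Y)$ of $b$ has $\rho(b')=\eta u^{2e}$. The class $b'$ together with $M-1$ copies of $a'$ contradicts \eqref{eq:local}.
\end{proof}

Local maps are supplied by real Seiberg--Witten theory.

\begin{proposition}\label{prop:real}
Let $Z$ be a compact, connected, oriented $4$-manifold with an orientation-preserving involution $\tau$ whose fixed set has a $2$-dimensional component. Suppose that $\partial Z$ consists of $2M$ copies of an integer homology sphere $Y$, exchanged in pairs by $\tau$. Let $\Gamma$ be a $\tau$-invariant disjoint union of embedded spheres of negative square in the interior of $Z$. Assume that
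\begin{enumerate}
\item[(i)] $\Gamma$ is characteristic and $H_1(Z\smallsetminus\Gamma;\F)=0$;
\item[(ii)] $\Gamma\cdot\Gamma=\sigma(Z)$;
\item[(iii)] the $(-1)$-eigenspace of $\tau$ on $H_2(Z;\mathbb R)$ is negative definite.
\end{enumerate}
Then there is a local map $S^0\to\SWF(Y)^{\wedge M}$.
\end{proposition}

\begin{proof}
Let $W$ be the complement of an invariant open tubular neighborhood of $\Gamma$. By (i), $b_1(W)=0$ and $W$ has a unique spin structure. The associated spin$^c$ structure extends over $Z$ with $c_1=\PD[\Gamma]$. Hence a component of $\Gamma$ of square $-k_i$ contributes to $\partial W$ the lens space $S^3_{k_i}(O)$, with a spin structure whose correction term is $(k_i-1)/4$. Choose a $\tau$-invariant metric on $W$ which is a product near the boundary and has positive scalar curvature on these lens spaces. This is possible because $\tau$ acts on them by maps of circle bundles over spheres: use invariant round metrics on the bases, invariant connections, and short fibers.

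By (a) and (b), the $\Pin$-equivariant relative Bauer--Furuta invariant of $W$ is a stable map
\begin{equation}\label{eq:BF}
\big(\C^{-\sigma(W)/8}\big)^+\longrightarrow \big(H^+(W)\oplus\C^{\sum(k_i-1)/8}\big)^+\wedge\SWF(Y)^{\wedge 2M}.
\end{equation}
Deleting a negative sphere raises the signature by one, so (ii) says that $-\sigma(W)=\sum(k_i-1)$. The two powers of $\C$ in \eqref{eq:BF} are therefore equal.

We now take the real part of \eqref{eq:BF}, as in \cite{KMT25,KMT24}; see also \cite{Mon22}. The involution $\tau$ preserves the spin structure. Its lift $\tilde\tau$ to the spinors satisfies $\tilde\tau^2=-1$, because the fixed set has a component of codimension two. Thus $I=j\tilde\tau$ is an involution which commutes with $j$, acts antilinearly on spinors, and acts as $-\tau^*$ on forms. The Seiberg--Witten map, the double Coulomb condition of \cite{Kha15,KLS23} and the spectral projections on $\partial W$ are all natural under isometries. So the finite-dimensional approximation defining \eqref{eq:BF} can be made $I$-equivariant, and its restriction to the $I$-fixed sets is $\Z/4$-equivariant. We identify these fixed sets.

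For a pair of copies of $Y$ exchanged by $\tau$, an $I$-fixed configuration has the form $(c,Ic)$, where $c$ is an arbitrary configuration on the first copy. Projection to $c$ is $\Z/4$-equivariant and identifies the approximate flow on the fixed set with the approximate flow for $Y$. So each pair contributes one factor $\SWF(Y)$. On each space of spinors in the approximation, including the one belonging to the union of the lens spaces, $I$ is antilinear. Its fixed subspace has half the real dimension, and it is a sum of copies of the rotation representation of $\Z/4$ because $j^2=-1$. All spinorial suspensions are thus halved, and they still cancel. Finally, $H^+(W)^I=0$ by (iii).

We obtain a $\Z/4$-equivariant stable map $S^0\to\SWF(Y)^{\wedge M}$. On the fixed sets of $-1$ the spinors vanish, and the map is induced by the linear operator $d^+$, with its gauge and boundary conditions, on $\tau$-anti-invariant forms. Its kernel and cokernel are the anti-invariant parts of $H^1(W;\mathbb R)$ and $H^+(W)$. Both are zero, so the map is local.
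\end{proof}

It remains to build $Z$ from a slice disk.

\begin{proposition}\label{prop:cover}
Let $K$ be any knot, and let $p$ and $P$ be as in Theorem~\ref{thm:even}. If $P(K_{p,1})$ has finite order in $\mathcal C$, then there is a triple $(Z,\tau,\Gamma)$ as in Proposition~\ref{prop:real} with $Y=S^3_1(K)$.
\end{proposition}

\begin{proof}
Put $J=K_{p,1}$, and suppose that the connected sum of $N$ copies of $P(J)$ is slice. Orient $P$ so that its winding number $w$ is positive. Write $p=nm$, where $n\ge2$ is a power of $2$ and $m$ is odd. Let $D$ be the largest power of $2$ dividing $wp$.

\emph{Step 1: the branch set.}
The split union of $N$ copies of $P(J)$ bounds a connected planar surface in $B^4$. Attach a $0$-framed $2$-handle along each of the $N$ companions $J$. In the boundary of such a handle, $P(J)$ appears as the mirror image of $P(O)$, so it bounds a disk in the handle. These disks close up the planar surface to a sphere $F_0$.

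Next attach a $0$-framed $2$-handle along a meridian of each copy of $J$. The boundary is again $S^3$, and the belt circles of the new handles form a split union of $N$ copies of $J=K_{p,1}$. Attach a $(+1)$-framed $2$-handle along each of their companions $K$, so that the attaching region contains the cable. With respect to this framing the cable is the $(p,1-p)$-curve, so in the oriented boundary of the handle it is the positive torus knot $T_{p,p-1}$. For $1\le i\le N$, let $F_i$ be the sphere made of the cocore of the $i$th meridional handle and the cone on the $i$th torus knot.

Finally, attach $N-1$ three-handles along spheres separating the copies of $K$. The result is a simply connected $4$-manifold $X$ bounded by $N$ copies of $Y$. It has signature $N$ and Euler characteristic $2N+2$, and it contains the disjoint union $F=F_0\sqcup\dots\sqcup F_N$.

The three rounds of $2$-handles give a basis $a_i,b_i,g_i$ of $H_2(X)$ whose only nonzero products are $a_i\cdot b_i=g_i\cdot g_i=1$. With suitable orientations,
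\[
[F_0]=w\sum_i a_i,\qquad [F_i]=-a_i+pg_i\quad(1\le i\le N).
\]
The group $H_1(X\smallsetminus F)$ is generated by the meridians $\mu_0,\dots,\mu_N$, with relations $\mu_i=w\mu_0$ and $p\mu_i=0$ coming from $b_i$ and $g_i$. It is therefore cyclic of order $wp$.

\emph{Step 2: the cover.}
Let $Z'\to X$ be the $\Z/D$-cover branched along $F$ in which $\mu_0$ maps to $1$. The branching order is $D$ along $F_0$ and $n$ along the other spheres. Let $X^\circ$ be the complement of small open balls around the $N$ cone points, and let $\pi\colon Z^\circ\to X^\circ$ be the restricted cover. Since $Y$ is a homology sphere, $\partial Z'$ consists of $ND$ copies of $Y$, permuted freely. Let $\tau$ be the element of order two in $\Z/D$. It fixes the preimage of $F_0$.

We claim that $H_1(Z^\circ;\F)=0$. Let $H$ be the kernel of $\pi_1(X\smallsetminus F)\to\Z/D$, and let $H'$ be the kernel of $H\to H_1(H;\F)$. Then $\pi_1(X\smallsetminus F)/H'$ is a finite $2$-group with cyclic abelianization. It is therefore cyclic, of order at most $D$, and so $H'=H$. Since $H$ surjects onto $\pi_1(Z^\circ)$, the claim follows.

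We also claim that $Z^\circ$ is spin. Let $\widetilde F\subset Z^\circ$ be the preimage of $F$. All branching orders are even, so the Riemann--Hurwitz formula gives
\[
w_2(Z^\circ)=\pi^*w_2(X)+\PD[\widetilde F].
\]
Let $\mathcal L$ be the line bundle with $c_1(\mathcal L)=(wp/D)\sum\PD(g_i)$. This class reduces to $w_2(X)$. Since $[F_0]+w\sum_{i\geq1}[F_i]=wp\sum g_i$, the bundle $\mathcal L^{D}$ has a section over $X^\circ$ which vanishes to order $1$ along $F_0$, to order $w$ along the other $F_i$, and nowhere else. Away from $F$, its $D$th roots form our cover. The tautological root is a section of $\pi^*\mathcal L$ which vanishes along $\widetilde F$ to the odd orders $1$ and $wn/D$. Hence $\PD[\widetilde F]=\pi^*w_2(X)$ modulo $2$, and $w_2(Z^\circ)=0$.

\emph{Step 3: signatures.}
Let $\chi$ be a character of $\Z/D$, and write $\chi(\mu_i)=e^{2\pi\sqrt{-1}\,\theta_i}$ with $0\le\theta_i<1$. Then $\theta_1=\dots=\theta_N=k/p$ for an integer $k$. If we replace each cone by a pushed-in Seifert surface of $T_{p,p-1}$, then by the $G$-signature theorem (see \cite{Gil81}) the $\chi$-eigenspace of the branched cover has signature
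\[
\sigma(X)-2\sum_{i=0}^N\theta_i(1-\theta_i)\,F_i\cdot F_i=N-2Nk(p-k).
\]
There is no boundary term, since the cover is trivial over $\partial X$. Each of the $N$ small balls contributes to this number the Levine--Tristram signature of $T_{p,p-1}$ at $\chi(\mu_1)$, which is zero if $k=0$. For $k>0$ it is a signed count of the numbers $\frac{r}{p}+\frac{s}{p-1}$ with $0<r<p$ and $0<s<p-1$. Those in the interval $(\frac kp,1+\frac kp)$ count negatively and the others count positively \cite{Lit79}. The result is
\[
-(p-1)(p-2)+2\binom{k-1}{2}+2\binom{p-k-1}{2}=2-2k(p-k).
\]
So the $\chi$-signature of $Z^\circ$ is $N$ if $k=0$, and is $-N$ otherwise. Exactly $D/n$ characters have $k=0$, whence
\begin{equation}\label{eq:sig}
\sigma(Z^\circ)=\frac{ND}{n}\,(2-n).
\end{equation}

Suppose that $\chi(\tau)=-1$. Then $\chi$ is faithful, so it is nontrivial on every $\mu_i$. The $\chi$-eigenspace of $H_*(Z';\C)$ therefore has the Euler characteristic of the pair $(X,F)$, which is zero. As the next step shows, the links of the cone points of $Z'$ are rational homology spheres, so $Z'$ satisfies Lefschetz duality over $\C$. The eigenspace vanishes in degrees $0$, $1$ and $4$. In degree $3$ it has dimension $N$, because $H_3(Z')\cong H^1(Z',\partial Z')\cong\widetilde H^0(\partial Z')$. Hence it has dimension $N$ in degree $2$. Its signature is $-N$, so it is negative definite. Thus the $(-1)$-eigenspace of $\tau$ on $H_2(Z^\circ;\mathbb R)=H_2(Z';\mathbb R)$ is negative definite.

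\emph{Step 4: resolving the cone points.}
There are $ND/n$ cone points in $Z'$. Each is modeled on the hypersurface $z^n=x^p+y^{p-1}$, with its stabilizer $\Z/n$ acting on the coordinate $z$. This hypersurface is weighted homogeneous, with weights $m(p-1)$, $p-1$, $p$ for $z$, $x$, $y$. Its link is Seifert fibered over a sphere with coordinate $z/x^m$. There are $n$ fibers of order $p-1$, permuted by $\Z/n$, and one fiber of order $m$. The Euler number is
\[
-\frac1{m(p-1)}=-n+\frac1m+n\,\frac{p-2}{p-1}.
\]
By \cite{OW71} (compare \cite[Section~2]{KPT25}), there is a $\Z/n$-equivariant resolution $\Pi$ which is a negative definite, star-shaped plumbing of spheres. The central sphere has square $-n$. One leg is a single sphere of square $-m$, and each of the other $n$ legs is a chain of $p-2$ spheres of square $-2$. (When $m=1$, the first leg is created by blowing up the point $x=0$ of the central sphere.) The determinant of $\Pi$ is $\pm(p-1)^{n-1}$, so $\partial\Pi$ is an $\F$-homology sphere.

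Let $\Gamma_\Pi$ consist of the central sphere and the spheres at even distance from it. These are disjoint, and their union is invariant. It is characteristic, since $m$ is odd and $n$ and $p-2$ are even. Moreover
\begin{equation}\label{eq:wu}
\Gamma_\Pi\cdot\Gamma_\Pi-\sigma(\Pi)=-n(p-1)+\big(2+n(p-2)\big)=2-n.
\end{equation}

Form $Z$ by gluing $ND/n$ copies of $\Pi$ equivariantly to $Z^\circ$, and let $\Gamma$ be the union of the copies of $\Gamma_\Pi$. Step 2 shows that $\Gamma$ is characteristic and that $H_1(Z;\F)=0$. The form of $\Pi$ is nondegenerate modulo $2$, so each component of $\Gamma$ has a mod $2$ dual class orthogonal to the other components. Hence $H_1(Z\smallsetminus\Gamma;\F)=0$, and (i) holds. Equations \eqref{eq:sig} and \eqref{eq:wu} give (ii). Step 3 and the definiteness of $\Pi$ give (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:even}]
Suppose that the sum of $N$ copies of $L=P(K_{p,1})$ is slice. By Propositions~\ref{prop:cover} and~\ref{prop:real}, there is a local map $S^0\to\SWF(S^3_1(K))^{\wedge M}$. Proposition~\ref{prop:arf} gives $V_0(K)=0$, so $V_0(L)=0$ by Lemma~\ref{lem:V0}. Since $-L$ is concordant to the sum of $N-1$ copies of $L$, subadditivity gives $V_0(-L)=0$. Then $V_0(-K)=0$, again by Lemma~\ref{lem:V0}. The second part of Proposition~\ref{prop:arf} now yields $\Arf(K)=0$, a contradiction.
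\end{proof}

\section{Obstructing finite order of odd cables}\label{sec:odd}

The arguments of \cite{HKPS22,KP22} follow the involution on knot Floer homology through the cabling operation, starting from a companion whose complex resembles that of $E$. We avoid computing the involution. We use only that the complexes of a cable and of its mirror image have no torsion summand in common.

\begin{theorem}\label{thm:odd}
Let $K$ be any knot and let $p\ge2$. If $K_{p,1}$ has finite order in $\mathcal C$, then $\Arf(K_{p,1})=0$.
\end{theorem}

Let $\R=\F[U,V]$ and $\bar\R=\R/(UV)$. All complexes over these rings are finitely generated, free and bigraded, with $U$, $V$ and $\partial$ of bidegrees $(-2,0)$, $(0,-2)$ and $(-1,-1)$. The Alexander grading is half the difference of the two gradings, and it is an integer. Write $C(J)$ for the knot Floer complex of $J$ over $\R$, and $\bar C(J)=C(J)/(UV)$. Let $\Phi$ and $\Psi$ be the formal derivatives of $\partial$ with respect to $U$ and $V$, in a homogeneous basis. They take cycles to boundaries. We use the following facts from \cite{HM17,Zem19}.

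The complex $C(-J)$ is dual to $C(J)$. Inverting either variable makes the homology of $C(J)$ free of rank one, and the homology of $C(J)/(U,V-1)$ is $\F$. There is a homotopy equivalence $\iota$ of $C(J)$ which exchanges the two variables and the two gradings, and which satisfies $\iota^2\simeq1+\Phi\Psi$. Connected sum corresponds to tensor product, with involution $(1+\Phi\otimes\Psi)(\iota\otimes\iota)$. A concordance induces a grading-preserving chain map which commutes with $\iota$ up to homotopy and is a quasi-isomorphism modulo $(U,V-1)$.

Call $x\in C(J)$ an \emph{$r$-generator}, for $r\ge1$, if it has bidegree $(0,0)$, satisfies $\partial x\in(UV)^rC(J)$, and represents the nonzero class of $C(J)/(U,V-1)$. Call it a \emph{generator} if moreover $\partial x=0$. For degree reasons, every $r$-generator is a generator once $r$ is large.

Suppose that $C(J)$ has a generator $x$ and that $C(-J)$ also has a generator. The latter is a chain map $C(J)\to\R$ sending $x$ to $1$. Taking $A$ to be its kernel, we get a splitting of complexes
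\begin{equation}\label{eq:split}
C(J)=\R x\oplus A.
\end{equation}
The complex $A$ becomes acyclic when $U$ or $V$ is inverted. So $H_*(A)$ is finite-dimensional over $\F$, and it is the torsion submodule of $H_*(C(J))$. In particular $[x'+\iota x']\in H_*(A)$ for every generator $x'$.

For thin knots, the following lemma can be read off from the computations in \cite{HM17}; compare \cite[Question~1]{KP22}.

\begin{lemma}\label{lem:trace}
Suppose that $C(-J)$ has a generator, and that $C(J)$ has a generator $x$ with $[\iota x]=[x]$. Then $\Arf(J)=0$.
\end{lemma}

\begin{proof}
Write $\iota$ in block form with respect to \eqref{eq:split}. The block from $\R x$ to $A$ is null-homotopic, so the diagonal block $\iota_A$ satisfies $\iota_A^2\simeq1+\Phi\Psi$ on $A$.

Let $\Lambda=\F[\phi,\psi]/(\phi^2,\psi^2)$, with $\phi$ and $\psi$ of bidegrees $(1,-1)$ and $(-1,1)$. Let $\kappa$ be the automorphism of $\Lambda$ exchanging $\phi$ and $\psi$. Consider the complex of $\Lambda$-modules
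\[
B=\big(A\otimes_\F\Lambda,\ \partial+U\phi+V\psi\big).
\]
This is the tensor product of $A$ with the Koszul resolution of $\F$ over $\R$, so it has the same bigraded homology as $A/(U,V)$. The commutator of its differential with $\partial/\partial U$ is $\Phi+\phi$. Thus $\Phi\simeq\phi$, and likewise $\Psi\simeq\psi$, by $\Lambda$-linear homotopies. It follows that the chain map $\iota_A\otimes\kappa$ has square homotopic to $1+\phi\psi$.

As a complex of bigraded vector spaces, $A$ deformation retracts onto $H_*(A)$. The ideal $(\phi,\psi)$ is nilpotent, so the homological perturbation lemma gives a $\Lambda$-linear, grading-preserving homotopy equivalence between $B$ and a complex $(B_0,\partial_0)$ with $B_0=H_*(A)\otimes\Lambda$. Transferring $\iota_A\otimes\kappa$, we obtain a $\kappa$-semilinear map $\iota_0$ of $B_0$ which negates the Alexander grading and satisfies
\begin{equation}\label{eq:square}
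\iota_0^2=1+\phi\psi+\partial_0h+h\partial_0
\end{equation}
for some $\Lambda$-linear map $h$.

For a $\Lambda$-linear endomorphism of the finitely generated free module $B_0$, let $T$ denote the coefficient of $\phi\psi$ in its trace. On the right side of \eqref{eq:square}, $T$ takes the value $\dim H_*(A)$ modulo $2$. If $(c_{ik})$ is the matrix of $\iota_0$ in a homogeneous basis, then the trace of the left side is $\sum_{i,k}c_{ik}\,\kappa(c_{ki})$. The terms indexed by $(i,k)$ and $(k,i)$ are exchanged by $\kappa$, so for $i\ne k$ their contributions to $T$ cancel. A diagonal entry $c_{ii}$ has even Alexander grading, so it lies in the span of $1$ and $\phi\psi$. Then $c_{ii}\kappa(c_{ii})=c_{ii}^2$ is a scalar. Hence $T(\iota_0^2)=0$, and $\dim H_*(A)$ is even.

Let $f(t)$ be the graded Euler characteristic of $H_*(A)$. Computing the Euler characteristic of $A/(U,V)$ from $B_0$ gives
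\[
\Delta_J(t)=1+(1-t)(1-t^{-1})f(t).
\]
Since $f(-1)$ is even, $\Delta_J(-1)\equiv1\pmod 8$. By Levine's criterion \cite{Lev66}, $\Arf(J)=0$.
\end{proof}

Complexes over $\bar\R$ are classified up to homotopy equivalence by graded immersed multicurves with local systems, in a vertical strip punctured at the heights $\Z+\frac12$ \cite{KWZ23,Han23}. Direct sums correspond to unions. The multicurve of $\bar C(J)$ consists of one arc crossing the strip and some \emph{closed components}. If $\varepsilon(J)=0$, then the arc is horizontal \cite{HW23}, and so $\bar C(J)\simeq\bar\R\oplus\bar A$, where $\bar A$ corresponds to the closed components. The next lemma refines the observation in \cite{HW23} that a closed component of a cable encloses punctures from a single residue class of heights.

\begin{lemma}\label{lem:chiral}
Let $K$ and $K'$ be knots and let $p\ge2$. No closed component of the multicurve of $K_{p,1}$ is homotopic in the punctured strip to a closed component of the multicurve of $K'_{p,-1}$.
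\end{lemma}

\begin{proof}
The punctured strip retracts onto a graph with vertex set $\Z$ and two edges for each puncture, which pass it on the left (L) and on the right (R). Each closed component is represented by a unique cyclically reduced edge path.

For a knot, such a path passes at least two different punctures. To see this, let $U\partial_1+V\partial_2$ be the linear part of the differential in a reduced model over $\R$. Then $\partial^2=0$ implies $\partial_1\partial_2+\partial_2\partial_1=0$. On a summand of the complex modulo $UV$ given by a loop around a single puncture, $\partial_1\partial_2+\partial_2\partial_1$ would be invertible.

By \cite[Theorem~1]{HW23}, the closed components for the $(p,q)$-cable arise as follows. Draw $p$ copies of each closed component of the companion, in columns numbered $1,\dots,p$ from left to right. Stretch and shift the $i$th column so that height $h$ becomes $ph+q(\frac{p+1}2-i)$. Then slide all punctures horizontally onto one vertical line. The effect on a reduced path in column $i$ is to insert $p-1$ edges wherever the path runs from one puncture of that column to the next. The new edges pass punctures from later columns on the left, and punctures from earlier columns on the right. The new path is again reduced.

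Let $H$ be the height of the highest puncture passed by the new path. The path descends at least to the puncture at height $H-p$. It always passes each of the punctures at heights $H-1,\dots,H-p+1$ on the same side. These sides, read downwards, form a word which depends only on the homotopy class of the curve. The word and the residue of $H$ modulo $p$ are
\[
\mathrm L^{p-i}\mathrm R^{i-1},\quad H\equiv\tfrac12-i\quad(q=1);\qquad\qquad
\mathrm R^{i-1}\mathrm L^{p-i},\quad H\equiv i-\tfrac12\quad(q=-1).
\]
A word of the first kind equals one of the second kind only when $i=1$ for both or $i=p$ for both. In either case the two residues are $\frac12$ and $-\frac12$ in some order, and these differ modulo $p$.
\end{proof}

\begin{lemma}\label{lem:nil}
Let $A$ and $A'$ be complexes, both over $\R$ or both over $\bar\R$, which have no common noncontractible summand up to homotopy equivalence. Then there is an integer $k$ such that any composite of $k$ grading-preserving chain maps $A\to A$, each factoring through $A'$, is null-homotopic.
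\end{lemma}

\begin{proof}
The spaces of grading-preserving maps are finite-dimensional, so the Krull--Schmidt theorem holds for reduced complexes, and hence in the homotopy category. The maps factoring through $A'$ span an ideal in the finite-dimensional algebra of homotopy classes of endomorphisms of $A$. If this ideal were not nilpotent, it would contain a nonzero idempotent. Its image would be a summand both of $A$ and of a sum of copies of $A'$. An indecomposable summand of that image would then be common to $A$ and $A'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
Put $J=K_{p,1}$, $C=C(J)$ and $C'=C(-J)$. Choose $N\ge1$ such that the sum of $N+1$ copies of $J$ is slice. We then have concordance maps $f\colon C^{\otimes N}\to C'$ and $f'\colon (C')^{\otimes N}\to C$. The operations
\[
\Theta(x)=f(x\otimes\dots\otimes x),\qquad\Theta'(x')=f'(x'\otimes\dots\otimes x')
\]
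take $r$-generators to $r$-generators, and generators to generators.

A knot of finite order has $\varepsilon=0$ \cite{Hom14}. Hence $\bar C(J)\simeq\bar\R\oplus\bar A$ and $\bar C(-J)\simeq\bar\R\oplus\bar A'$, and in particular both complexes have $1$-generators. Since $-J=(-K)_{p,-1}$, Lemma~\ref{lem:chiral} shows that $\bar A$ and $\bar A'$ have no common noncontractible summand.

We first show that $C$ has a generator. Let $x$ be an $r$-generator, and write $\partial x=(UV)^ry$. Then $y$ is a cycle; let $o(x)$ be its class in $H_*(\bar C(J))$. Both gradings of $y$ are odd, so $o(x)\in H_*(\bar A)$. If $o(x)=0$, say $y\equiv\partial z$ modulo $UV$, then $x+(UV)^rz$ is an $(r+1)$-generator. By the Leibniz rule,
\[
o(\Theta x)=g_*\,o(x),\qquad\text{where}\quad g(c)=\sum_{i=1}^{N}f\big(x^{\otimes(i-1)}\otimes c\otimes x^{\otimes(N-i)}\big).
\]
Modulo $UV$, the map $g$ is a grading-preserving chain map. Since $o(x)\in H_*(\bar A)$ and $o(\Theta x)\in H_*(\bar A')$, we may replace $g$ by its block $\bar A\to\bar A'$. The same applies to $\Theta'$. So $o((\Theta'\Theta)^kx)$ is the image of $o(x)$ under a composite of $k$ endomorphisms of $\bar A$ factoring through $\bar A'$. By Lemma~\ref{lem:nil}, it vanishes for large $k$. Thus an $(r+1)$-generator exists, and by induction $C$ has a generator. By symmetry, so does $C'$.

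We may now split $C\cong\R\oplus A$ and $C'\cong\R\oplus A'$ as in \eqref{eq:split}. By Krull--Schmidt, $A$ and $A'$ reduce modulo $UV$ to $\bar A$ and $\bar A'$, up to homotopy equivalence. A noncontractible complex stays noncontractible modulo $UV$, so $A$ and $A'$ have no common noncontractible summand either.

For a generator $x$, put $\alpha(x)=[x+\iota x]\in H_*(A)$. Because $\Phi$ takes cycles to boundaries, the involution on $C^{\otimes N}$ sends the class of $x^{\otimes N}$ to that of $(\iota x)^{\otimes N}$. A telescoping sum then gives
\[
\alpha(\Theta x)=g'_*\,\alpha(x),\qquad\text{where}\quad g'(c)=\sum_{i=1}^{N}f\big(x^{\otimes(i-1)}\otimes c\otimes(\iota x)^{\otimes(N-i)}\big).
\]
As before, we may replace the chain map $g'$ by its block $A\to A'$, and Lemma~\ref{lem:nil} shows that $\alpha((\Theta'\Theta)^kx)=0$ for large $k$. Lemma~\ref{lem:trace} now gives $\Arf(J)=0$.
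\end{proof}

Combining the two parities gives the main result.

\begin{theorem}\label{thm:main}
Let $K\subset S^3$ be a knot with $\Arf(K)=1$. Then every iterated cable of $K$ has infinite order in $\mathcal C$. In particular, Conjecture~\ref{conj} holds for $K$.
\end{theorem}

\begin{proof}
Let $K_0=K$ and $K_i=(K_{i-1})_{p_i,q_i}$ for $1\le i\le r$. Suppose that $K_r$ has finite order, so that $\varepsilon(K_r)=0$. By \cite[Theorem~2]{Hom14}, a cable $L_{p,q}$ has $\varepsilon=0$ only if $\varepsilon(L)=0$ and $|q|=1$. Hence every $q_i$ is $\pm1$. Since $\Delta_{L_{p,\pm1}}(t)=\Delta_L(t^p)$, each cabling with $p_i$ odd preserves the Arf invariant.

If all the $p_i$ are odd, then $\Arf(K_r)=1$. After mirroring we may assume that $q_r=1$, and this contradicts Theorem~\ref{thm:odd}. Otherwise, let $i$ be the first index with $p_i$ even. Then $\Arf(K_{i-1})=1$, and after mirroring we may assume that $q_i=1$. The remaining cablings form a pattern $P$ of nonzero winding number with $P(O)=O$, and $K_r=P((K_{i-1})_{p_i,1})$. This contradicts Theorem~\ref{thm:even}.
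\end{proof}

\begin{remark}
The hypothesis says only that $\det K\equiv\pm3\pmod 8$. It holds, for instance, for the strongly negative-amphicheiral knots $4_1$, $6_3$, $8_{12}$, $8_{17}$ and $8_{18}$. It also holds for $L\#E$ whenever $\Arf(L)=0$. So for every knot $L$, Conjecture~\ref{conj} is true for at least one of $L$ and $L\#E$.
\end{remark}

\begin{remark}
Applied to $J\#-J'$, Lemma~\ref{lem:trace} shows that knots with locally equivalent involutive complexes over $\F[U,V]$ have the same Arf invariant.
\end{remark}

The odd cables $E_{p,1}$ are linearly independent \cite{HKPS22}. Our arguments treat one cable at a time, which leaves the following question.

\begin{question}
If $\Arf(K)=1$, are the knots $K_{p,1}$, $p\ge2$, linearly independent in $\mathcal C$?
\end{question}

\section{Slice cables in homology spheres}\label{sec:homology}

The Arf invariant is defined for knots in any integer homology sphere, and it obstructs sliceness in any integer homology ball. One might therefore expect Theorem~\ref{thm:main} to hold in that generality. It does not. The construction below uses the twisted interval bundle behind Kawauchi's proof that $E$ is rationally slice \cite{Kaw09}, and we claim no novelty for the contractible filling itself.

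\begin{proposition}\label{prop:example}
Let $Y=S^3_{-1/2}(E)$, and let $K\subset Y$ be the core of the surgery. Then $\Arf(K)=1$, but $Y$ bounds a contractible $4$-manifold in which $K_{2,1}$ bounds an embedded disk.
\end{proposition}

\begin{proof}
Let $X$ be the exterior of $E$, with meridian $\mu$ and longitude $\lambda$. It is also the exterior of $K$, so $\Arf(K)=1$. The meridian of $K$ is $\mu-2\lambda$, so the cable $K_{2,1}$ has slope $\mu$ on $\partial X$.

Since $E$ is strongly negative-amphicheiral, $X$ has a free orientation-reversing involution $\varphi$. In meridional and longitudinal coordinates on $\partial X=\mathbb R^2/\Z^2$, it acts by $(s,t)\mapsto(s+\frac12,-t)$. Let $W$ be the quotient of $X\times[-1,1]$ by $(x,r)\mapsto(\varphi(x),-r)$. Then $W$ is orientable and $\partial W=X\cup Q$, where $Q$ is the image of $\partial X\times[-1,1]$. The meridional circles make $Q$ a Seifert space over the disk with two exceptional fibers of order two. Its fiber slope is $\mu$ and its rational longitude is $\lambda$.

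Zero surgery on $K_{2,1}$ also has the form $X\cup Q'$, where $Q'$ is a Seifert space over the disk with two exceptional fibers of order two, fiber slope $\mu$ and rational longitude $\lambda$. One of the exceptional fibers is the core $\gamma$ of this surgery. There is a fiber-preserving diffeomorphism $Q'\to Q$, and it preserves $\mu$ and $\lambda$ up to sign. The maps $(s,t,r)\mapsto(\pm s,\pm t,r)$ of $Q$ realize all changes of sign. So the zero surgery is diffeomorphic to $\partial W$, with $\gamma$ going to an exceptional fiber of $Q$.

Attach a $2$-handle to $W$ along $\gamma$ so as to undo the zero surgery. The resulting manifold $W'$ has boundary $Y$, and the cocore of the handle is a disk bounded by $K_{2,1}$. The group $\pi_1(X)$ has index two in $\pi_1(W)$ and is normally generated by $\mu$. The class of $\gamma$ lies outside $\pi_1(X)$, and its square is conjugate to $\mu^{\pm1}$. Hence $W'$ is simply connected. It has connected boundary and Euler characteristic one, so it is contractible.
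\end{proof}

\begin{remark}
The proof of Proposition~\ref{prop:arf} depends on the ambient manifold being $S^3$. The equality $F_{W_-,\s}(y)=F_{W_-,\bar\s}(y)$ was deduced from $H^0_{S^1}(S^3)=\F$, and in a general homology sphere these two classes may differ by a torsion element.
\end{remark}

Our obstructions are smooth, and Proposition~\ref{prop:example} shows that they cannot be replaced by an argument which applies equally to all homology spheres. This suggests a last question, which includes the one raised in \cite{ACMPS23} for $K=E$.

\begin{question}
Is there a knot $K\subset S^3$ with $\Arf(K)=1$ such that $K_{2,1}$ is topologically slice?
\end{question}

\end{document}
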